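\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{Problem}{Problem}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\LI}{L_{\rm I}}
\newcommand{\LII}{L_{\rm II}}
\newcommand{\LIII}{L_{\rm III}}
\numberwithin{equation}{section}

\begin{document}
\title{A complete intersection theorem for matchings\\ in complete graphs and complete bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of $k$-matchings of a graph is $t$-intersecting if every two of its members have at least $t$ edges in common. We determine the largest size of such a family in $K_N$ for all $N,k,t$, and in $K_{n_1,n_2}$ for all parameters except $k=n_1=n_2$. As in the Ahlswede--Khachatrian theorem, the maximum is attained by the family of all $k$-matchings that contain at least $t+s$ edges of a fixed $(t+2s)$-matching, for some $s$. No parameter is assumed to be large. In particular, we prove the bound conjectured by Godsil and Meagher for perfect matchings, and we find the sharp Erd\H{o}s--Ko--Rado threshold for injections. In the excluded case of permutations, we prove the bound conjectured by Ellis, Friedgut and Pilpel up to a factor of $3$ for every $n$ and $t$. The proofs are elementary.
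\end{abstract}

\section{Introduction}

Write $[n]=\{1,\dots,n\}$. A family of sets is \emph{$t$-intersecting} if any two of its members, equal or not, have at least $t$ common elements. For a family $\G$ and a set $B$ of size $t+2s$, the members of $\G$ that contain at least $t+s$ elements of $B$ form a $t$-intersecting family. It is called a \emph{Frankl family} of $\G$, and a \emph{$t$-star} when $s=0$.

Erd\H{o}s, Ko and Rado \cite{EKR} proved that $t$-stars are the largest $t$-intersecting subfamilies of $\binom{[n]}k$ when $n$ is large. Ahlswede and Khachatrian removed every restriction on the parameters.

\begin{Theorem}[\cite{AK97}]\label{AK}
For all $1\le t\le k\le n$, some Frankl family is a largest $t$-intersecting subfamily of $\binom{[n]}k$.
\end{Theorem}

We are concerned with the analogous question for matchings. Let $\M_k(G)$ be the set of $k$-matchings of a graph or hypergraph $G$, each viewed as a set of edges. If $G$ is the complete $r$-partite $r$-uniform hypergraph with parts of sizes $n_1\le\dots\le n_r$, we write $\M_k(n_1,\dots,n_r)$.

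\begin{Problem}
How large can a $t$-intersecting subfamily of $\M_k(G)$ be?
\end{Problem}

Let $G$ be $K_N$ or $K_{n_1,n_2}$, and let $m$ be its matching number, so that $m=\lfloor N/2\rfloor$ or $m=n_1$. Fix a matching $\{e_1,\dots,e_m\}$. The natural candidates are
\[
\F_s=\{M\in\M_k(G): |M\cap\{e_1,\dots,e_{t+2s}\}|\ge t+s\},\qquad 0\le s\le (m-t)/2 .
\]

If $G=K_{n,n}$ and $k=n$, the matchings are permutations, and the problem goes back to Frankl and Deza \cite{DF}. Ellis, Friedgut and Pilpel \cite{EFP} showed that $t$-stars are optimal for $n\ge n_0(t)$, and conjectured that some $\F_s$ is always optimal. Keller, Lifshitz, Minzer and Sheinfeld \cite{KLMS} showed that $t$-stars are optimal for $n\ge C_0t$, where $C_0$ is an absolute constant. Keller, Kupavskii, Lifshitz and Sheinfeld recently proved the conjecture for large $n$.

\begin{Theorem}[\cite{KKLS}]\label{KKLS}
There is $n_0$ such that for all $n>n_0$ and $1\le t\le n$, some $\F_s$ is a largest $t$-intersecting subfamily of $\M_n(n,n)$.
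\end{Theorem}

If $G=K_{n_1,n_2}$ and $k<n_2$, the matchings are injections, partial permutations or generalized permutations. The case $t=1$ was settled in \cite{KL,LW,BH,BM}. For general $t$, Borg \cite{Borg} and Brunk and Huczynska \cite{BH} proved that $t$-stars are optimal when $n_2$ is large in terms of $k$ and $t$. The paper \cite{BH} also treats injections at the opposite extreme, where $k$ is large in terms of $k-t$ and $n_2-k$. Mammoliti \cite{Mam} extended the results on $t$-stars to $r$ parts. Zhao, Feng, Wang and Zhang then used \cite{KLMS} to make the threshold independent of $k$.

\begin{Theorem}[\cite{ZFWZ}]\label{ZFWZ}
Let $r\ge2$ and $1\le t\le k\le n_1\le\dots\le n_r$. If $n_2\ge\max\{C_0(t+1),\,t+4((t+1)^t-1)\}$, then the largest $t$-intersecting subfamilies of $\M_k(n_1,\dots,n_r)$ are the $t$-stars.
\end{Theorem}

For $G=K_N$, the case $t=1$ was studied by Meagher and Moura \cite{MM} and by Kamat and Misra \cite{KM}. Godsil and Meagher \cite{GM} conjectured that $t$-stars are optimal for perfect matchings whenever $N\ge3t+2$ (see \cite{FMS}). Lindzey \cite{Lin} proved this for $N$ large in terms of $t$, and Fallat, Meagher and Shirazi \cite{FMS} proved it for $t=2$. An earlier preprint \cite{Pre} announces a theorem of this kind by compression, but \cite{Lin,FMS} treat the question as open.

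Our main result is the analogue of Theorem \ref{AK} for all these matchings other than permutations.

\begin{Theorem}\label{main}
Let $G$ be $K_N$, or $K_{n_1,n_2}$ with $n_1\le n_2$, and let $1\le t\le k\le m$. In the bipartite case assume that $k<n_2$. Then every $t$-intersecting family $\F\subseteq\M_k(G)$ satisfies
\[
|\F|\le\max_{0\le s\le(m-t)/2}|\F_s| .
\]
\end{Theorem}

The bound is attained, since each $\F_s$ is $t$-intersecting. Comparing the families $\F_s$ gives our second result.

\begin{Theorem}\label{star}
Let $1\le t\le k$.
\begin{enumerate}
\item[\rm(1)] If $N\ge\max\{2k,3t+2\}$ and $\F\subseteq\M_k(K_N)$ is $t$-intersecting, then
\[
|\F|\le\binom{N-2t}{2k-2t}(2k-2t-1)!! .
\]
\item[\rm(2)] If $r\ge2$, $k\le n_1\le\dots\le n_r$, $n_2\ge\max\{k+1,2t+1\}$ and $\F\subseteq\M_k(n_1,\dots,n_r)$ is $t$-intersecting, then
\[
|\F|\le((k-t)!)^{r-1}\prod_{i=1}^r\binom{n_i-t}{k-t}.
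\]
\end{enumerate}
The bound in {\rm(1)} fails if $N=2k\le 3t+1$ and $k\ge t+4$. The bound in {\rm(2)} fails for $\M_k(k,n)$ if $t+4\le n\le2t$ and $k\ge t+2$.
\end{Theorem}

Part (1) with $N=2k$ is the bound conjectured by Godsil and Meagher. Part (2) lowers the threshold for the bound in Theorem \ref{ZFWZ} to $2t+1$ whenever $k<n_2$.

Two limitations should be stated. We determine the maximum size, but we do not prove that Frankl families are the only extremal families. We also do not settle the permutation case for $n\le n_0$, which by Theorems \ref{KKLS} and \ref{main} is all that remains of the problem for complete bipartite graphs. For permutations we prove the following uniform estimate.

\begin{Theorem}\label{perm}
For all $1\le t\le n$, every $t$-intersecting family $\F\subseteq\M_n(n,n)$ satisfies $|\F|\le3\max_s|\F_s|$.
\end{Theorem}

The proof of Theorem \ref{main} uses the operation that switches a matching so that it contains a prescribed edge $ab$. For permutations this is the fixing operation of Cameron and Ku \cite{CK}, also used in \cite{KR,BH}. Its known drawback is that it can send two members of a family to the same matching. The new point is that these losses can be recovered. Some are repaired at the edge $ab$ itself, and each of the others produces a gain at some edge through $a$. Averaging over $b$ then gives an edge at which nothing is lost.

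Section \ref{reduce} carries this out and reduces the problem to weighted set systems. Section \ref{sets} solves the weighted problem and completes the proof of Theorem \ref{main}. Theorems \ref{star} and \ref{perm} are proved in Sections \ref{secstar} and \ref{secperm}, and Section \ref{end} contains some remarks.

\section{Proof of Theorem \ref{main}: reduction to set systems}\label{reduce}

Let $G,m,k,t$ be as in Theorem \ref{main}. In the bipartite case, denote the parts by $V_1$ and $V_2$, with $|V_i|=n_i$. We use $+$ and $-$ for adding and removing elements of a set.

Let $P$ be a matching of $G$. An edge is \emph{live} for $P$ if it belongs to $P$ or is disjoint from every edge of $P$. For matchings $X$ and $Y$, let $\ip XY_P$ be the number of edges of $X\cap Y$ that are live for $P$. A family $\F\subseteq\M_k(G)$ is \emph{$P$-admissible} if $\ip ML_P\ge t$ for all $M,L\in\F$. Let $\alpha(P)$ be the largest size of such a family. We wish to determine $\alpha(\varnothing)$. When $|P|=m$, the only live edges are those of $P$.

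\begin{Lemma}\label{step}
If $|P|<m$, then there is an edge $e$, disjoint from all edges of $P$, such that $\alpha(P+e)\ge\alpha(P)$.
\end{Lemma}

The rest of this section proves Lemma \ref{step}. Fix $P$ and a largest $P$-admissible family $\F$. Unless stated otherwise, ``live'' and $\ip\cdot\cdot$ refer to $P$. Fix a vertex $a$ not covered by $P$, taking $a\in V_1$ in the bipartite case. Let $\Gamma$ be the set of neighbours of $a$ that are not covered by $P$. Since $|P|<m$, the vertex $a$ exists and $\Gamma\ne\varnothing$.

A matching $X$ is a \emph{$t$-cover} if $\ip XL\ge t$ for all $L\in\F$. Every member of $\F$ is a $t$-cover. By maximality, every $k$-matching that contains a $t$-cover belongs to $\F$.

\subsection{Switching}

Fix $b\in\Gamma$, and write $\ip\cdot\cdot_b$ for $\ip\cdot\cdot_{P+ab}$. An edge that avoids $a$ and $b$ is live for $P+ab$ exactly when it is live for $P$. For a $k$-matching $M$, let $M^-$ be obtained by deleting the edges at $a$ and at $b$, and put
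\[
M^+=\begin{cases}
M^-+ab+xy,&\text{if $M$ contains two distinct edges $ax$ and $by$},\\
M^-+ab,&\text{if exactly one edge of $M$ meets $\{a,b\}$},\\
M,&\text{if no edge of $M$ meets $\{a,b\}$}.
\end{cases}
\]
Then $M^+$ is a $k$-matching of $G$. Call $M\in\F$ \emph{loose} if $M^-$ is a $t$-cover, and define
\[
\G_b^0=\{M^+:M\in\F\}\cup\{M\in\F:M\text{ is loose}\}.
\]
For a $(k-1)$-matching $\pi$ of $G-a-b$, let $\F_\pi=\{M\in\F:M^+=\pi+ab\}$. We call $\pi$ a \emph{collision at $b$} if $\pi$ is not a $t$-cover and $|\F_\pi|=2$.

\begin{Lemma}\label{fiber}
The following hold.
\begin{enumerate}
\item[\rm(1)] $\G_b^0$ is $(P+ab)$-admissible.
\item[\rm(2)] Distinct members of $\F_\pi$ share no edge at $a$ or $b$. If $L\in\F$ and $\ip L\pi<t$, then each member of $\F_\pi$ shares an edge at $a$ or $b$ with $L$, and so $|\F_\pi|\le2$.
\item[\rm(3)] $|\G_b^0|$ is at least $|\F|$ minus the number of collisions at $b$.
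\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $M,L\in\F$. Their common edges that avoid $a$ and $b$ survive in $M^+$ and $L^+$. If they share an edge at $a$ or $b$, then $ab\in M^+\cap L^+$. If they share two live edges $ax$ and $by$, then $xy$ is also live and lies in $M^+\cap L^+$. Hence $\ip{M^+}{L^+}_b\ge\ip ML\ge t$. If $M$ is loose, then $\ip{M^-}{L^-}\ge t$, which gives $\ip ML_b\ge t$ and $\ip M{L^+}_b\ge t$.

(2) Let $M\in\F_\pi$. If $ab\in M$, then $M=\pi+ab$. If $ax\in M$ with $x\ne b$, then $M=\pi-xy+ax+by$ when $\pi$ has an edge $xy$, and $M=\pi+ax$ otherwise. The same reasoning applies at $b$. So one edge at $a$ or $b$ determines $M$. The second statement follows from $M^-\subseteq\pi$ and $\ip LM\ge t$.

(3) Suppose that $\pi$ is a $t$-cover. We claim that every $M\in\F_\pi$ is loose. This is clear if $M^-=\pi$. Otherwise $M=\pi-xy+ax+by$ and $M^-=\pi-xy$. For $L\in\F$, we have $\ip L{M^-}=\ip L\pi$ if $xy\notin L$, and $\ip L{M^-}=\ip LM$ if $xy\in L$. Both are at least $t$, which proves the claim.

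Thus $\G_b^0$ contains all of $\F_\pi$ when $\pi$ is a $t$-cover. It contains $\pi+ab$ whenever $\F_\pi\ne\varnothing$. It also contains the members of $\F$ that miss both $a$ and $b$. Now (3) follows from (2).
\end{proof}

\subsection{Collisions}

Let $\pi$ be a collision at $b$, with $\F_\pi=\{M_1,M_2\}$. By Lemma \ref{fiber}(2), some member of $\F$ shares an edge $ax_1$ with one of these two matchings and an edge $by_2$ with the other. We may therefore write
\[
\pi=W+x_1y_1+x_2y_2,\qquad M_1=W+ax_1+by_1+x_2y_2,\qquad M_2=W+ax_2+by_2+x_1y_1 .
\]
Here $y_1$ does not exist if $M_1$ misses $b$, and $x_2$ does not exist if $M_2$ misses $a$. Edges involving a vertex that does not exist are omitted throughout. The named vertices are distinct, and the edges of $M_1\triangle M_2$ form the hexagon $a\,x_1y_1\,b\,y_2x_2$ or a path in it.

Let $X$ be a $t$-cover with $\ip XW<t$. Then $X$ contains a live edge of $M_1\setminus W$ and a live edge of $M_2\setminus W$. These two edges are disjoint, so they form one of the pairs
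\[
\text{I: }\{ax_1,\,by_2\},\qquad\text{II: }\{ax_2,\,by_1\},\qquad\text{III: }\{x_1y_1,\,x_2y_2\}.
\]
The matching $X$ contains no other edge of the hexagon, and consequently $\ip XW=t-1$.

A member $L\in\F$ with $\ip LW<t$ is a \emph{witness} of the collision. Its \emph{type} is the pair that it contains. A witness of type I exists by our labelling. The collision is
\begin{itemize}
\item of \emph{kind 1} if all its witnesses have type I;
\item of \emph{kind 2} if it has witnesses of types I and II, but none of type III;
\item of \emph{kind 3} if it has a witness of type III.
\end{itemize}
For kinds 2 and 3 all six vertices exist, and interchanging the indices $1$ and $2$ interchanges types I and II. For a collision of kind 1, define the $k$-matching
\[
R=W+x_1y_2+ax_2+by_1 .
\]
When two collisions are compared, the data of the second carry a tilde.

\begin{Lemma}\label{repair}
Add to $\G_b^0$ the matching $R$ for each collision of kind $1$ at $b$, and all $k$-matchings containing $W+ab$ for each collision of kind $2$ at $b$. The resulting family is $(P+ab)$-admissible. Moreover, the matchings $R$ are distinct, and none of them contains $ab$ or belongs to $\G_b^0$.
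\end{Lemma}

\begin{proof}
We first compare the added matchings with $\G_b^0$. Let $X=W+x_1y_2$ for kind 1 and $X=W+ab$ for kind 2, and let $L\in\F$. If $L$ is not a witness, then $\ip X{L^+}_b\ge t$ and $\ip XL_b\ge t$. If $L$ is a witness, then $L^+$ contains $ab$, and for kind 1 it also contains the live edge $x_1y_2$. So again $\ip X{L^+}_b\ge t$. A witness $L$ cannot be loose, since the $t$-cover $L^-$ would then contain the pair III.

Next take two collisions, the first of kind 1 and the second of kind 1 or 2. We show that $\ip W{\tilde W}\ge t$. Suppose not. The matching $W+ax_1$ is a $t$-cover, because all witnesses of the first collision have type I. It therefore contains one of the three pairs of the second collision. As it misses $b$, this is the pair III.

We extend $W+ax_1$ to a $k$-matching without adding an edge of $\tilde W$. If both $y_1$ and $x_2$ exist, add $\{by_1,x_2y_2\}$ or $\{by_2,x_2y_1\}$; at least one of these sets avoids $\tilde W$. If only $y_1$ exists, add $by_1$. If only $x_2$ exists, add $by_2$. If neither exists, nothing needs to be added. The result lies in $\F$ and is a witness of type III for the second collision, a contradiction.

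Now take two collisions of kind 2. We show that $\ip W{\tilde W}\ge t-1$, which suffices because $ab$ is live. Suppose that $\ip W{\tilde W}\le t-2$. Each $\tilde M_i$ has just one edge outside $\tilde W$ that avoids $a$ and $b$. Hence both $\tilde M_1$ and $\tilde M_2$ are witnesses of the first collision. From $\ip{\tilde M_1}W=t-1$ we get $\tilde x_2\tilde y_2\in W$. But $\tilde M_2$ has type I or II and contains $a\tilde x_2$, so $\tilde x_2\in\{x_1,x_2\}$. This is impossible, since $W$ misses $x_1$ and $x_2$. Admissibility follows.

Finally, let $L$ be a witness of a collision of kind 1. Then $\ip L{R^-}=t-1$, so $R^-$ is not a $t$-cover. Since $ab\notin R$, and every member of $\G_b^0$ that does not contain $ab$ is loose, we have $R\notin\G_b^0$. If $\tilde R=R$, then $\tilde W\subseteq R^-$, so $L$ is also a witness of the second collision. It has type I there, so $\tilde x_1=x_1$ and $\tilde y_2=y_2$. The matching $R$ now determines $W$, $x_2$ and $y_1$, and the two collisions coincide.
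\end{proof}

Let $\G_b$ be a maximal $(P+ab)$-admissible family containing the family in Lemma \ref{repair}. Call $S\in\G_b$ \emph{new} if $ab\in S$ and $S\ne M^+$ for all $M\in\F$. A new matching does not belong to $\G_b^0$. Let $g_b$ be the number of new members of $\G_b$, and let $c_b$ be the number of collisions of kinds 2 and 3 at $b$. Lemmas \ref{fiber} and \ref{repair} give
\begin{equation}\label{balance}
|\G_b|\ge|\F|-c_b+g_b .
\end{equation}

\subsection{Averaging over $b$}

\begin{Lemma}\label{average}
$\sum_{b\in\Gamma}g_b\ge\sum_{b\in\Gamma}c_b$.
\end{Lemma}

\begin{proof}
Each collision of kind 2 or 3 will \emph{claim} one or two pairs $(v,S)$, where $v\in\Gamma$ and $S$ is a new member of $\G_v$. A sole claim has weight $1$, and two claims have weight $1/2$ each. It suffices to show that no pair receives total weight more than $1$.

In the bipartite case we have $b,x_1,x_2\in V_2$ and $y_1,y_2\in V_1$. For each collision we then fix a vertex $u\in V_2$ not covered by $M_1$, which is possible because $k<n_2$.

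\medskip\noindent\textbf{Claims of kind 2.}
Choose witnesses $\LI$ and $\LII$ of types I and II. The collision claims $(b,S)$, where $S=W+ab+D$ and
\[
D=\begin{cases}\{x_1x_2,\ y_1y_2\},&G=K_N,\\
\{x_1y_2,\ y_1z\},&G=K_{n_1,n_2}.\end{cases}
\]
Here $z\in\{x_2,u\}$ is chosen so that $y_1z\notin\LI$. By construction $S\in\G_b$. In both cases $\LI$ contains no edge of $D$, and $\LII$ contains no edge of $D$ other than possibly $x_1y_2$.

To see that $S$ is new, suppose that $M^+=S$ with $M\in\F$. If $G=K_N$, then by Lemma \ref{fiber}(2), $M$ shares an edge at $a$ or $b$ with each of $\LI$ and $\LII$. So $M$ contains $\{ax_1,by_1\}$ or $\{ax_2,by_2\}$. This puts $x_1y_1$ or $x_2y_2$ in $S$, which is false. If $G$ is bipartite, then $M$ shares $ax_1$ or $by_2$ with $\LI$. Hence $M=W+ax_1+by_2+y_1z$, and $\ip M\LII=\ip W\LII<t$, a contradiction.

\medskip\noindent\textbf{Claims of kind 3.}
The collision makes one claim for each of the types I and II that occurs among its witnesses. To define a claim, choose the labelling so that this type is I, and choose witnesses $\LI$ and $\LIII$ of types I and III. Since $ax_1$ is live, $x_1\in\Gamma$. The claim is $(x_1,S)$, where $S=W+ax_1+D$ and
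\[
D=\begin{cases}\{y_1y_2,\ bx_2\},&G=K_N,\\
\{by_1,\ y_2u\},&G=K_{n_1,n_2}.\end{cases}
\]
Switching $M_1$ and $M_2$ at the edge $ax_1$ shows that $\G_{x_1}$ contains
\[
W+ax_1+by_1+x_2y_2\qquad\text{and}\qquad W+ax_1+by_2+x_2y_1 .
\]
No matching meets both $\{by_1,x_2y_2\}$ and $\{by_2,x_2y_1\}$. Hence $\ip L{W+ax_1}_{x_1}\ge t$ for all $L\in\G_{x_1}$, and $S\in\G_{x_1}$ by maximality.

Neither $\LI$ nor $\LIII$ contains an edge of $D$, so
\begin{equation}\label{tight}
\ip\LI{S-ax_1}=\ip\LIII{S-ax_1}=t-1 .
\end{equation}
Apply Lemma \ref{fiber}(2) with $x_1$ in place of $b$. A member of $\F$ that is switched to $S$ shares an edge at $a$ or $x_1$ with $\LI$, so it contains $ax_1$. It then shares no such edge with $\LIII$, a contradiction. Thus $S$ is new.

\medskip\noindent\textbf{A claim of kind 2 is not shared.}
Suppose that a second collision claims the same pair $(b,S)$. If it has kind 3, then by \eqref{tight} its witness $\tilde L_{\rm I}$ satisfies $\ip{\tilde L_{\rm I}}{S-ab}=t-1$. So $\tilde L_{\rm I}$ is a witness of the first collision. But it contains $ab$, so it has neither type I nor type II, a contradiction.

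Suppose that the second collision has kind 2. Since $\tilde W\subseteq S-ab$, the matching $\LI$ is a witness for it, of type I or II. So $x_1$ and $y_2$ lie on the second hexagon, and $x_1y_2\notin\tilde W$. It follows that $\LII$ is a witness for it as well. The edges of $\LI$ and $\LII$ at $a$ and $b$ now show that the two hexagons coincide. Also $W=\tilde W$, since both consist of the edges of $S$ that avoid the hexagon. The two collisions are therefore equal.

\medskip\noindent\textbf{Sharing between claims of kind 3.}
Suppose that a second claim of kind 3 is also $(x_1,S)$, so that $\tilde x_1=x_1$. By \eqref{tight}, both $\LI$ and $\LIII$ are witnesses of the second collision. The first has type I there, since it contains $ax_1$. The second has type II or III. For a matching $L$, write $L(v)$ for the partner of a vertex $v$.

Suppose that $\LIII$ has type III for the second collision. Then $\tilde y_1=\LIII(x_1)=y_1$. If $G=K_N$, we get $\tilde y_2=S(y_1)=y_2$ and $\tilde b=\LI(y_2)=b$. If $G$ is bipartite, we get $\tilde b=S(y_1)=b$ and $\tilde y_2=\LI(b)=y_2$. In both cases $\tilde x_2=\LIII(y_2)=x_2$, and then $\tilde W=W$. So the two claims are the same.

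Suppose instead that $\LIII$ has type II, so that it contains the live edges $a\tilde x_2$ and $\tilde b\tilde y_1$. If $G$ is bipartite, then $\tilde b\tilde y_1\in S\setminus\tilde W$, and \eqref{tight} gives $\ip\LIII{\tilde W}\le t-2$. This is impossible for a witness. If $G=K_N$, then
\[
\tilde x_2=\LIII(a),\qquad \tilde b=S(\tilde x_2),\qquad \tilde y_1=\LIII(\tilde b),\qquad \tilde y_2=S(\tilde y_1),
\]
so the second claim is uniquely determined. Its collision has witnesses of all three types, and hence this claim has weight $1/2$. Exchanging the roles of the two claims shows that the first has weight $1/2$ as well.

In every case the total weight on a pair is at most $1$.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{step}]
By \eqref{balance} and Lemma \ref{average}, some $b\in\Gamma$ satisfies $|\G_b|\ge|\F|=\alpha(P)$. Take $e=ab$.
\end{proof}

\section{Proof of Theorem \ref{main}: weighted set systems}\label{sets}

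Let $w$ be a nonnegative weight function on the subsets of $[m]$ that depends only on the size of a set. For $i+j\le m$, let $\psi(i,j)$ be the total weight of the sets that contain a given $i$-set and avoid a given $j$-set disjoint from it. Put
\[
\A_s=\{A\subseteq[m]:|A\cap[t+2s]|\ge t+s\}.
\]
The next lemma is proved by the generating-set and pushing-pulling exchanges of Ahlswede and Khachatrian \cite{AK97,AK99}, arranged as in Filmus \cite{Fil}; see also \cite{BE} for other weighted versions. Hypothesis \eqref{steep} lets us finish without knowing which $\A_s$ is the heaviest.

\begin{Lemma}\label{weighted}
Let $1\le t\le m$, and suppose that
\begin{equation}\label{steep}
\psi(i-1,j+1)\ge j\,\psi(i,j)\qquad\text{whenever } i\ge1\text{ and } i+j\le m .
\end{equation}
Then some $\A_s$ with $0\le s\le(m-t)/2$ has maximum weight among the $t$-intersecting families of subsets of $[m]$.
\end{Lemma}

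\begin{proof}
By adding $\varepsilon(m+1)^{m-|A|}$ to $w(A)$ and letting $\varepsilon\to0$, we may assume that all weights are positive and that \eqref{steep} is strict. Let $\A$ be a $t$-intersecting family of maximum weight. By the usual shifting \cite{EKR}, we may assume that $A-y+x\in\A$ whenever $A\in\A$, $y\in A$, $x\notin A$ and $x<y$. By maximality, $\A$ is closed under taking supersets.

Let $\ell$ be least such that membership in $\A$ depends only on the intersection with $[\ell]$. From now on we regard $\A$ as a family of subsets of $[\ell]$, where an $i$-set has weight $\omega_i=\psi(i,\ell-i)$. It still has maximum weight, and $\omega_{i-1}>(\ell-i)\omega_i$. If $\A$ contains a $t$-set, then $\A=\A_0$. So assume that all members have more than $t$ elements.

\medskip\noindent\textbf{Step 1.} \emph{We have $\ell=t+2s$ for some $s\ge1$ with $t\ge s^2-s+2$.}

Let $\B_i$ consist of the $i$-sets $A\in\A$ with $\ell\in A$ and $A-\ell\notin\A$. Some $\B_i$ is nonempty by the choice of $\ell$. Suppose that $A\in\B_i$, $C\in\A$ and $|(A-\ell)\cap C|<t$. Then $\ell\in C$, $C-\ell\notin\A$ and $|A\cap C|=t$. Also $A\cup C=[\ell]$, since otherwise we could shift $\ell$ in $A$ to a point outside $A\cup C$. Thus
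\begin{equation}\label{gen}
C\in\B_{\ell+t-i}\quad\text{and}\quad A\cup C=[\ell].
\end{equation}

Suppose that $\B_i\ne\varnothing$ and $i'=\ell+t-i\ne i$. By \eqref{gen}, deleting $\B_{i'}$ and adding the sets $A-\ell$ with $A\in\B_i$ gives a $t$-intersecting family. Hence $|\B_i|\omega_{i-1}\le|\B_{i'}|\omega_{i'}$. So $\B_{i'}\ne\varnothing$, and the same inequality holds with $i$ and $i'$ exchanged. Multiplying gives $\omega_{i-1}\omega_{i'-1}\le\omega_i\omega_{i'}$. This is false, because $i,i'>t$ implies $i,i'<\ell$. Therefore $\ell=t+2s$ with $s\ge1$, and only $\B=\B_{t+s}$ is nonempty.

Some $x<\ell$ is missed by at least a fraction $s/(\ell-1)$ of the members of $\B$. Add $A-\ell$ for each such member $A$, and delete the other members of $\B$. By \eqref{gen} the result is $t$-intersecting, so
\[
s\,\omega_{t+s-1}\le(t+s-1)\,\omega_{t+s}.
\]
Since $\omega_{t+s-1}>s\,\omega_{t+s}$, we obtain $t\ge s^2-s+2$. In particular $t\ge2$.

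\medskip\noindent\textbf{Step 2.} \emph{The family $\A$ is invariant under all permutations of $[\ell]$.}

Let $p\le\ell$ be largest such that $\A$ is invariant under the permutations of $[p]$, and suppose that $p<\ell$. For $1\le i\le p$, let $\X_i$ consist of the sets $A\in\A$ such that $|A\cap[p]|=i$, $p+1\notin A$, and $A-x+(p+1)\notin\A$ for $x\in A\cap[p]$. Some $\X_i$ is nonempty, because $\A$ is shifted and $p$ is maximal. By symmetry, there is a family $\Y_i$ of subsets of $\{p+2,\dots,\ell\}$ with
\[
\X_i=\Big\{I\cup Y:I\in\tbinom{[p]}i,\ Y\in\Y_i\Big\}.
\]
Put
\[
\X_i^*=\Big\{I\cup\{p+1\}\cup Y:I\in\tbinom{[p]}{i-1},\ Y\in\Y_i\Big\}.
\]
This family is disjoint from $\A$, and its weight is $\omega(\X_i^*)=\frac i{p-i+1}\omega(\X_i)$.

Suppose that $A^*\in\X_i^*$, $C\in\A$ and $|A^*\cap C|<t$. For each $x\in[p]\setminus A^*$, the set $A=A^*-(p+1)+x$ belongs to $\A$. This forces $x\in C$, $p+1\notin C$ and $|A\cap C|=t$. In particular $A\cup C\supseteq[p]$. The set $C-x+(p+1)$ meets $A$ in only $t-1$ points, so it is not in $\A$. Moreover $A\cap C\subseteq[p]$, since otherwise we could shift a point of $A\cap C$ in $A$ to $p+1$. Thus
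\begin{equation}\label{push}
C\in\X_{p+t-i}\quad\text{and}\quad A^*\cap C\subseteq[p].
\end{equation}
Note also that if $C^*\in\X_i^*$ is obtained from $C\in\X_i$ by moving one point to $p+1$, then $|A^*\cap C^*|\ge|A^*\cap C|$. These two facts show that both exchanges below preserve the $t$-intersecting property.

First suppose that $\X_i\ne\varnothing$ and $i'=p+t-i\ne i$. Deleting $\X_{i'}$ and adding $\X_i^*$ shows that $\frac i{p-i+1}\omega(\X_i)\le\omega(\X_{i'})$. So $\X_{i'}\ne\varnothing$, and the same inequality holds with $i$ and $i'$ exchanged. Multiplying gives
\[
ii'\le(p-i+1)(p-i'+1)=(i'-t+1)(i-t+1),
\]
which is false for $t\ge2$. Hence $p=t+2q$ for some $0\le q<s$, and only $\X=\X_{t+q}$ is nonempty.

If $\varnothing\in\Y_{t+q}$, then $\A$ contains every $(t+q)$-subset of $[p]$. This forces $\A=\A_q$, contrary to $p<\ell$. So each member of $\X$ contains some $y\in\{p+2,\dots,\ell\}$. Let $\X^y$ consist of the members of $\X$ that contain $y$. Delete $\X\setminus\X^y$, and add the members of $\X^*_{t+q}$ that contain $y$. Maximality gives $\frac{t+q}{q+1}\omega(\X^y)\le\omega(\X)-\omega(\X^y)$, that is,
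\[
\omega(\X^y)\le\frac{q+1}{t+2q+1}\,\omega(\X).
\]
Summing over the $2(s-q)-1$ values of $y$ yields $t+2q+1\le(q+1)(2s-2q-1)$. Therefore
\[
t\le(q+1)(2s-2q-3)+1\le\frac{(2s-1)^2}8+1<s^2-s+2,
\]
contradicting Step 1.

\medskip
By Step 2, $\A$ consists of all subsets of $[\ell]$ of at least a certain size. Since $\B_{t+s}\ne\varnothing$, this size is $t+s$, and $\A=\A_s$.
\end{proof}

We now take $w(A)$ to be the number of $k$-matchings $M$ of $G$ with $\{i:e_i\in M\}=A$. By symmetry this depends only on $|A|$. The weight of $\A_s$ is $|\F_s|$, and $\psi(i,j)$ counts the $k$-matchings that contain $i$ prescribed edges among $e_1,\dots,e_m$ and avoid $j$ others.

\begin{Lemma}\label{ratio}
Let $h_i=N-2i$ if $G=K_N$, and $h_i=n_2-i$ if $G=K_{n_1,n_2}$. Then $\psi(i-1,j+1)\ge h_i\,\psi(i,j)$ whenever $i\ge1$ and $i+j\le m$.
\end{Lemma}

\begin{proof}
Let $ab$ be one of the $i$ prescribed edges, with $a\in V_1$ in the bipartite case. Take a matching $M$ counted by $\psi(i,j)$, and one of the $h_i$ neighbours $x$ of $a$ that the prescribed edges do not cover. Put $M_x=M-ab-xy+ax+by$ if $M$ has an edge $xy$, and $M_x=M-ab+ax$ otherwise. Then $M_x$ contains the other $i-1$ prescribed edges, and it avoids $ab$ and the $j$ forbidden edges. We recover $x$ as the partner of $a$ in $M_x$, and $M$ as $M_x^+$.
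\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Applying Lemma \ref{step} $m$ times gives a matching $P$ with $|P|=m$ and $\alpha(P)\ge\alpha(\varnothing)$. By symmetry we may take $P=\{e_1,\dots,e_m\}$. If $\G$ is $P$-admissible, then the sets $\{i:e_i\in M\}$ with $M\in\G$ form a $t$-intersecting family of weight at least $|\G|$. Since $h_i\ge m-i\ge j$, Lemma \ref{ratio} gives \eqref{steep}. Lemma \ref{weighted} now shows that $\alpha(P)\le\max_s|\F_s|$.
\end{proof}

\section{Proof of Theorem \ref{star}}\label{secstar}

Let $1\le s\le(m-t)/2$. Counting $\F_s\setminus\F_{s-1}$ and $\F_{s-1}\setminus\F_s$ gives
\[
|\F_s|-|\F_{s-1}|=\binom{t+2s-2}s\psi(t+s,s)-\binom{t+2s-2}{s-1}\psi(t+s-1,s+1).
\]
By Lemma \ref{ratio}, we have $|\F_s|\le|\F_{s-1}|$ whenever
\begin{equation}\label{dec}
s\,h_{t+s}\ge t+s-1 .
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{star}]
(1) Put $f=N-2t$. Then $t\le f-2$ and $f\ge4s$, so
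\[
s\,h_{t+s}-(t+s-1)\ge s(f-2s)-(f+s-3)=(s-1)(f-2s-3)\ge0 .
\]
Thus \eqref{dec} holds for every $s$, and Theorem \ref{main} gives $|\F|\le|\F_0|$, which is the stated bound.

(2) First let $r=2$, and put $f=n_2-t$. Then $t\le f-1$ and $f\ge2s$, so
\[
s\,h_{t+s}-(t+s-1)\ge s(f-s)-(f+s-2)=(s-1)(f-s-2)\ge0 .
\]
Again $|\F|\le|\F_0|$.

For $r\ge3$ we use the projection argument of \cite{Mam,ZFWZ}. Delete from each edge its vertex in the last part. This maps $\F$ onto a $t$-intersecting subfamily of $\M_k(n_1,\dots,n_{r-1})$. Each fiber can be identified with a $t$-intersecting subfamily of $\M_k(k,n_r)$. By the case $r=2$, a fiber has at most $(k-t)!\binom{n_r-t}{k-t}$ members. The bound follows by induction on $r$.

It remains to prove sharpness. Let $N_j$ be the number of $k$-matchings that contain a given $j$-matching. Then
\[
|\F_1|-|\F_0|=(t+2)N_{t+1}-(t+1)N_{t+2}-N_t .
\]
For perfect matchings of $K_N$, put $f=N-2t$ and $c=3t+1-N$. The difference equals $N_{t+2}\,(c(f-4)+f-6)$, which is positive for $c\ge0$ and $f\ge8$. For $\M_k(k,n)$ with $k\ge t+2$, put $f=n-t$ and $c=2t-n$. The difference equals $N_{t+2}\,(c(f-2)+f-3)$, which is positive for $c\ge0$ and $f\ge4$.
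\end{proof}

\section{Proof of Theorem \ref{perm}}\label{secperm}

For permutations we use a different reduction to set systems, which loses a constant factor.

\begin{Lemma}\label{merge}
If $\F\subseteq\M_n(n,n)$ is $t$-intersecting, then there is a $t$-intersecting family $\A$ of subsets of $[n]$ with $|\F|\le\sum_{A\in\A}(n-|A|)!$.
\end{Lemma}

\begin{proof}
Let $0\le h\le n$. For an injection $y:\{h+1,\dots,n\}\to[n]$, let $C_y$ be the set of its $h$ unused values, and let $\F_y$ be the set of members of $\F$ that extend $y$. By induction on $h$ we construct families $\A_y$ of subsets of $C_y$ such that
\begin{enumerate}
\item[(a)] $|\F_y|\le\sum_{A\in\A_y}(h-|A|)!$;
\item[(b)] $|y\cap y'|+|A\cap A'|\ge t$ for all $A\in\A_y$ and $A'\in\A_{y'}$, where $y$ and $y'$ have the same domain.
\end{enumerate}
The case $h=n$ is the lemma. For $h=0$, take $\A_y=\{\varnothing\}$ if $y\in\F$, and $\A_y=\varnothing$ otherwise.

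Let $h\ge1$. For $j\in C_y$, let $y_j$ extend $y$ by $h\mapsto j$. For $Z\subseteq C_y$, put $J_y(Z)=\{j\in C_y:Z\setminus\{j\}\in\A_{y_j}\}$, and define
\[
\A_y=\{Z:J_y(Z)\cap Z\ne\varnothing\}\ \cup\ \{Z\setminus\{j\}:j\in J_y(Z),\ |J_y(Z)|\ge2\}.
\]

To prove (b), let $c=t-|y\cap y'|$. For $j\in J_y(Z)$ and $j'\in J_{y'}(Z')$, the induction hypothesis says that $(Z\setminus\{j\})\cap(Z'\setminus\{j'\})$ has at least $c$ elements if $j\ne j'$, and at least $c-1$ elements if $j=j'$. So only the case $j=j'$ needs attention. If both sets arise from the first part of the definition, then $j\in Z\cap Z'$ supplies one more element. Otherwise we may assume that there is $i\in J_y(Z)\setminus\{j\}$. Then $(Z\setminus\{i\})\cap(Z'\setminus\{j\})$ has at least $c$ elements, and it lies in $(Z\cap Z')\setminus\{j\}$.

To prove (a), give each pair $(j,A)$ with $A\in\A_{y_j}$ the weight $(h-1-|A|)!$. The total weight is at least $|\F_y|$. Put $Z=A\cup\{j\}$. Charge the pair to $Z$ if $J_y(Z)=\{j\}$, and to $A$ otherwise. In either case the charged set lies in $\A_y$.

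A set $Z$ charged in the first way receives $(h-|Z|)!$. It receives nothing else, since any other charge to it would give a second element of $J_y(Z)$. Every other set $A$ is charged by at most $h-|A|$ pairs, and so receives at most $(h-|A|)!$. This proves (a).
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{perm}]
If $n-t\le2$, then distinct members of $\F$ differ by a transposition and have opposite parities, so $|\F|\le2$. Assume that $n-t\ge3$. The weight $w(A)=(n-|A|)!$ satisfies \eqref{steep}. By Lemmas \ref{merge} and \ref{weighted}, there is $s$ with
\[
|\F|\le\sum_{A\in\A_s}(n-|A|)! .
\]
On the other hand $|\F_s|=\sum_{A\in\A_s}D_{n-|A|}$, where $D_j$ is the number of derangements of $j$ points. The quantity $3D_j-j!$ equals $2,-1,1$ for $j=0,1,2$, and it is nonnegative for $j\ge3$. Since $n-t\ge3$, the complements of members of $\A_s$ that have size $1$ and $2$ are the vertices and edges of a connected graph. So there is at most one more vertex than there are edges. Hence the sum of $3D_{n-|A|}-(n-|A|)!$ over $A\in\A_s$ is positive, and $|\F|\le3|\F_s|$.
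\end{proof}

\section{Concluding remarks}\label{end}

The exclusion of permutations is used only in Lemma \ref{average}. There we need an unused way to complete $W$ and one further edge to a $k$-matching. In $K_N$ it comes from the third perfect matching on four vertices, and in $K_{n_1,n_2}$ from the spare vertex $u$. For permutations neither is available.

The obstruction is visible already for $n=3$. The even and the odd permutations of $[3]$ are cross-intersecting families of size $3$. However, there are no two families of size $3$ in which every member of one shares a fixed point with every member of the other. So no reduction to a fixed matching can preserve both sizes for all cross-intersecting pairs.

Theorem \ref{main} with $k=n_1=n-1$ and $n_2=n$ does give the Ellis--Friedgut--Pilpel bound, for every $n$, for families of permutations whose members pairwise agree in at least $t$ of the first $n-1$ positions. It would be very interesting to remove this condition. Two further problems are to describe all the extremal families in Theorem \ref{main}, and to extend the averaging argument to matchings of complete $r$-uniform hypergraphs.

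\end{document}
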